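\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dtr}{d_{\mathrm{tr}}}
\newcommand{\dpur}{d_{\mathrm{pur}}}
\newcommand{\Pprod}{\Pi_{\mathrm{prod}}}
\newcommand{\Psym}{\Pi_{\mathrm{sym}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cl}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}{Remark}

\title{The Gap between Tolerant and Non-tolerant\\ Testing of Quantum States}
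\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A non-tolerant tester receives copies of an unknown quantum state and separates the states that have a property from those that are far from it. A tolerant tester must also accept the states that are close to the property. For probability distributions, Chakraborty, Fischer, Ghosh, Mishra and Sen bounded the gap between the two tasks for label-invariant properties, and asked what survives without symmetry. We study this question for arbitrary properties of quantum states.

We prove that every property of $d$-dimensional states that is testable with $q$ copies is tolerantly testable in fidelity with $2^{\tO(\sqrt{q\log d})}$ copies. Thus testability with a constant number of copies always implies distance estimation with $d^{o(1)}$ copies. The states may be mixed, and the tester may have two-sided error and use collective measurements. In trace distance, the same number of copies separates distance $\gamma$ from distance slightly above $\sqrt{2\gamma}$. The square root is necessary: there is a property testable with constantly many copies for which separating $\gamma$ from $\sqrt\gamma$ takes $\Omega(d)$ copies.

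The upper bounds follow from a theorem on unentangled proofs. If a $\mathsf{QMA}(2)$-style verifier decides a problem about states using $w$ qubits of input copies and proofs, then $2^{O(\sqrt{w\log w})}$ copies decide it with no proofs. The main new tool is an amplification procedure that reaches soundness error $k^{-\Omega(k)}$ with $k$ copies of the proofs.
\end{abstract}

\section{Introduction}

Suppose that we can measure copies of an unknown quantum state $\rho$ of dimension $d$, and that we want to know whether $\rho$ belongs to a given set $\cP$ of states. In \emph{non-tolerant testing} we must accept when $\rho\in\cP$ and reject when $\rho$ is far from $\cP$. In \emph{tolerant testing} we must accept already when $\rho$ is close to $\cP$. The cost of either task is the number of copies it consumes. A non-tolerant tester with $q$ copies automatically withstands perturbations of size about $1/q$, but it says nothing about larger ones. Since prepared states are never exact, it is important to know what tolerance costs.

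For probability distributions, which are the diagonal states, Chakraborty, Fischer, Ghosh, Mishra and Sen~\cite{CFGMS} showed that the cost is at most quadratic, up to logarithmic factors, when the property is invariant under relabeling the domain. They asked how far such a theorem extends beyond symmetric properties. For quantum states, tolerant testers have been designed one property at a time, using the algebraic structure of the property. This paper gives a transformation that applies to every property of quantum states and to every tester.

\subsection{Our results}

The statements in this subsection are informal, and all proximity parameters in them are constants. We use the trace distance and the \emph{purified distance} $\sqrt{1-F^2}$, where $F$ is the fidelity. The two coincide on pure states. The notation $\tO(f)$ hides factors polylogarithmic in $f$.

\begin{theo}[Informal]\label{thm:main}
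If a property of $d$-dimensional states has a non-tolerant tester that uses $q$ copies, then it has a tolerant tester in purified distance that uses $2^{\tO(\sqrt{q\log d})}$ copies.
\end{theo}

Consequently, if a property is testable with a number of copies that depends only on the proximity parameter, then the fidelity of an unknown state with it can be estimated from $d^{o(1)}$ copies. Tomography would take $\Theta(d)$ copies for pure states and $\Theta(d^2)$ copies for mixed states. We assume neither symmetry nor convexity of the property, and nothing about the measurements or the type of error of the tester.

For mixed states in trace distance there is a threshold phenomenon. We locate the threshold up to a factor of $\sqrt2$.

\begin{theo}[Informal]\label{thm:trace}
For every property testable in trace distance with $q$ copies, $2^{\tO(\sqrt{q\log d})}$ copies suffice to distinguish distance at most $\gamma$ from distance slightly above $\sqrt{2\gamma}$. There is a property testable with $O(1)$ copies for which distinguishing distance at most $\gamma$ from distance at least $\sqrt\gamma$ requires $\Omega(d)$ copies.
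\end{theo}

So in trace distance the quadratic relation of~\cite{CFGMS} has no quantum counterpart, and Theorem~\ref{thm:main} would be false with the trace distance in place of the purified distance.

A tolerant tester would be easy to build if a trusted party supplied copies of the nearest state in $\cP$. This leads to testing with several unentangled proofs, the analogue for states of the class $\mathsf{QMA}(2)$. Our main technical result removes such proofs.

\begin{theo}[Informal]\label{thm:remove}
Suppose that a promise problem about states has a verifier with any number of unentangled proofs, and that its input copies and proofs occupy $w$ qubits in total. Then the problem can be decided with no proofs from $2^{O(\sqrt{w\log w})}$ copies.
\end{theo}

Bostanci et al.~\cite{BGH} ask whether unentangled proofs can make a state property of exponential copy complexity efficiently testable. By Theorem~\ref{thm:remove}, an $n$-qubit problem that needs $2^{\Omega(n)}$ copies has no verifier of size $o(n^2/\log n)$. The theorem rests on a new form of error reduction. Parallel repetition on $k$ copies of the proofs gives soundness error $2^{-\Omega(k)}$, and we do better by reusing the copies.

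\begin{theo}[Informal]\label{thm:amp}
With $k$ unentangled copies of the proofs and $O(k\log k)$ runs' worth of input copies, the soundness error of any such verifier can be reduced to $k^{-\Omega(k)}$.
\end{theo}

These results have two limitations. First, they concern only the number of copies, and the tolerant tester need not be computationally efficient. Second, the bound of Theorem~\ref{thm:main} is $d^{o(1)}$ only for $q=o(\log d/\log\log d)$. We do not know whether it can be made polynomial in $q$ and $\log d$, and the question of~\cite{BGH} remains open for verifiers of arbitrary polynomial size.

\subsection{Related works}

Tolerant testing was introduced by Parnas, Ron and Rubinfeld~\cite{PRR}. Whether it follows from non-tolerant testing depends on the model. It does not for strings~\cite{FF}. It does for dense graphs~\cite{FN}, even with polynomial loss~\cite{CS}, and for index-invariant properties in the Huge Object model~\cite{CFGLMS}. Deriving distance estimation from the removal of a proof has a precedent in the work of Lov\'asz and Vesztergombi on graphs~\cite{LV}. For distributions, uniformity exhibits an almost quadratic gap~\cite{Pan,VV}, which nearly matches the bound of~\cite{CFGMS}.

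Quantum property testing is surveyed in~\cite{MdW}. Tolerant testers are known for particular properties, such as being a stabilizer state~\cite{AD}, being a Gaussian state~\cite{IOPTZ}, or being equal to a reference state~\cite{Wang}. We are not aware of a published transformation that applies to arbitrary testers.

The closest earlier results concern a \emph{single} proof. Aaronson~\cite{Aar}, with a corrected argument by Harrow, Lin and Montanaro~\cite{HLM}, showed that one proof can be removed at polynomial cost. Jeronimo, Magrafta, Slote and Wu~\cite{JMSW} stated this for state testing. The method amplifies soundness by reusing the proof, and then replaces the proof by the maximally mixed state. It does not extend directly to several proofs, because a joint measurement can entangle them. One can reduce several proofs to one by a de Finetti theorem, but even the optimal trace-norm bounds depend polynomially on the dimension~\cite{JWX}, so this route costs $2^{\Omega(w)}$.

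We borrow several ideas. Replacing the proof by a fixed state and thresholding the resulting operator comes from~\cite{Aar,HLM}. The product test and the repetition of separable tests are due to Harrow and Montanaro~\cite{HM}. Finding a scale at which an entropy changes slowly is the averaging argument of correlation rounding and of information-theoretic de Finetti theorems~\cite{RT,BH}. Our lower bound uses the quantum second-moment method, as in~\cite{OW}. The new ingredients are the tree of tests in Theorem~\ref{thm:amp} and its combination with a bound on mutual information.

\paragraph*{Organization of the paper}
Section~\ref{sec:pre} fixes the definitions, and Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and the first half of Theorem~\ref{thm:trace}. Theorems~\ref{thm:remove} and~\ref{thm:amp} are proved in Sections~\ref{sec:remove} and~\ref{sec:amp}. Section~\ref{sec:lower} proves the second half of Theorem~\ref{thm:trace}.

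\section{Notation and definitions}\label{sec:pre}

All Hilbert spaces are finite-dimensional, input states have dimension at least $2$, and logarithms are to base $2$. For a unit vector $\ket v$ we write $v$ for the state $\ket v\bra v$. A \emph{test} is an operator $E$ with $0\preceq E\preceq I$. It accepts a state $\rho$ with probability $\Tr(E\rho)$.

\begin{defi}[Distances]
Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. The trace distance and the purified distance are
\[
\dtr(\rho,\sigma)=\tfrac12\|\rho-\sigma\|_1,\qquad \dpur(\rho,\sigma)=\sqrt{1-F(\rho,\sigma)^2}.
\]
\end{defi}

We use the following standard facts~\cite{Tom}. Both distances are metrics and do not increase under partial trace. They agree on pure states, and in general $\dtr\le\dpur\le\sqrt{2\dtr}$. By Uhlmann's theorem, if $\rho,\sigma$ are states on $\C^d$ and $\ket\psi\in\C^d\otimes\C^d$ purifies $\rho$, then some purification $\ket v\in\C^d\otimes\C^d$ of $\sigma$ has $\dpur(\psi,v)=\dpur(\rho,\sigma)$.

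\begin{defi}[Property and tester]
A \emph{property} is a nonempty closed set $\cP$ of states on $\C^d$. Fix one of the two distances. A \emph{$(\gamma,\gamma')$-tester} with $q$ copies is a test on $(\C^d)^{\otimes q}$ that accepts $\rho^{\otimes q}$ with probability at least $2/3$ if $\rho$ has distance at most $\gamma$ from $\cP$, and with probability at most $1/3$ if the distance is at least $\gamma'$. It is \emph{non-tolerant} if $\gamma=0$. In the \emph{mixed model} the input is arbitrary. In the \emph{pure model} the input and all members of $\cP$ are pure.
\end{defi}

\begin{defi}[Verifier with unentangled proofs]\label{def:verifier}
Let $\cY$ and $\cN$ be sets of states on a space $\cH$. Let $X=\cH^{\otimes q}$ and $B=B_1\otimes\cdots\otimes B_r$. A \emph{proof} is a unit vector in $B$ of the form $\ket{a_1}\otimes\cdots\otimes\ket{a_r}$. A test $M$ on $X\otimes B$ is a \emph{verifier} for $(\cY,\cN)$ if the following hold.
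\begin{itemize}
\item[(i)] Every $\rho\in\cY$ has a proof $v_\rho$ with $\Tr[M(\rho^{\otimes q}\otimes v_\rho)]\ge2/3$.
\item[(ii)] For every $\rho\in\cN$ and every proof $v$, we have $\Tr[M(\rho^{\otimes q}\otimes v)]\le1/3$.
\end{itemize}
The \emph{size} of the verifier is $\max\{2,\log\dim(X\otimes B)\}$. We call a copy of $X$ an \emph{input block} and a copy of $B$ a \emph{proof register}. We write $M_\rho=\Tr_X[M(\rho^{\otimes q}\otimes I)]$ for the test induced on $B$.
\end{defi}

\subsection{Useful facts}

If a test $E$ accepts a unit vector $\ket\Psi$ with probability at least $1-\delta^2$, then
\begin{equation}\label{eq:gentle}
\big\|\sqrt E\ket\Psi-\ket\Psi\big\|\le\delta,
\end{equation}
because $(I-\sqrt E)^2\preceq I-E$.

We use strong subadditivity of the von Neumann entropy and monotonicity of relative entropy~\cite{Tom}. The mutual information $I(A:A')_\tau$ is the relative entropy of $\tau$ with respect to $\tau_A\otimes\tau_{A'}$. Hence, if some test accepts $\tau$ with probability at least $a$ and accepts $\tau_A\otimes\tau_{A'}$ with probability at most $b\le1$, then
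\begin{equation}\label{eq:info}
I(A:A')_\tau\ge a\log(1/b)-1.
\end{equation}

\begin{lem}[Product test {\cite[Theorem 1]{HM}}]\label{lem:prod}
On $B\otimes B$, let $\Pprod=\bigotimes_{i=1}^r\frac12(I+\mathrm{SWAP}_i)$, where $\mathrm{SWAP}_i$ exchanges the two copies of $B_i$. There is an absolute constant $\kappa\in(0,1]$ with the following property. If $\ket\alpha\in B$ is a unit vector whose largest squared overlap with a proof is $1-\delta$, then $\Tr[\Pprod(\alpha\otimes\alpha)]\le1-\kappa\delta$.
\end{lem}

\begin{lem}[Banach~\cite{Ban}, see also~\cite{HKWGG}]\label{lem:banach}
If $\ket u$ lies in the symmetric subspace of $\cH^{\otimes t}$, then the maximum of $|\langle a_1\otimes\cdots\otimes a_t|u\rangle|$ over unit vectors $a_1,\dots,a_t$ is attained with $a_1=\cdots=a_t$.
\end{lem}

\begin{lem}[Random purification~\cite{TWZ,GML}]\label{lem:purify}
For all $d$ and $m$ there is a quantum channel that, for every state $\rho$ on $\C^d$, maps $\rho^{\otimes m}$ to $\E_\psi\,\psi^{\otimes m}$, where $\ket\psi\in\C^d\otimes\C^d$ is a uniformly random purification of $\rho$.
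\end{lem}

\section{Overview of our results}\label{sec:overview}

\subsection{Overview of Theorems~\ref{thm:main} and~\ref{thm:trace}}

By Lemma~\ref{lem:purify} we may assume that we hold copies of a purification $\psi$ of the input. A prover sends copies of a purification $v$ of the nearest state in $\cP$. The verifier compares $v$ with $\psi$ by swap tests and runs the non-tolerant tester on the remaining copies of $v$. The tester is only guaranteed to work on independent copies of one state, which is why the proofs must be unentangled. This verifier has size $O(q\log d)$, so Theorem~\ref{thm:remove} applies.

The lower bound comes from the property that the first qubit is $\ket0$. The fidelity with this property depends only on the weight of $\ket1$. The trace distance also depends on the coherence between $\ket0$ and $\ket1$, and a random unitary can hide that coherence.

\subsection{Overview of Theorems~\ref{thm:remove} and~\ref{thm:amp}}

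To remove the proofs we guess $k$ copies of them. The guess succeeds with some tiny probability, and the soundness error must be tinier still. Guessing the maximally mixed state loses about $w$ bits per copy, while parallel repetition gains only a constant number of bits per copy. We improve both quantities.

To increase the gain, arrange the $k$ copies at the leaves of a binary tree. Each node tests its left half against its right half. The test may entangle everything below the node, but it never touches the sibling of the node. So every node receives two unentangled states, and this is all that its test needs. Each level of the tree gains a constant number of bits per copy, and there are $\Theta(\log k)$ levels.

To decrease the loss, use the minimax theorem to fix a distribution on yes-instances, and guess the honest proof of an independent instance from that distribution. The loss is then the mutual information between the input copies and the proof copies. This can be far smaller than the entropy of the proofs. For example, if the input is Haar random and the proof equals the input, then $m$ input copies and $k$ proof copies share at most $\log\binom{m+k}{k}$ bits, in any dimension. In general, the mutual information is controlled by how fast the entropy per copy decreases as the number of copies grows. The total decrease is at most $w$, so for a well-chosen $k$ the loss is only $O(w\log\log k/\log k)$ bits per copy. The gain exceeds the loss once $\log k$ is a large multiple of $\sqrt{w\log w}$.

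\section{From non-tolerant to tolerant testers (Proof of Theorem~\ref{thm:main})}\label{sec:main}

\begin{theo}[Theorem~\ref{thm:main} and the first half of Theorem~\ref{thm:trace} formalized]\label{thm:main-formal}
Let $\cP$ be a property of states on $\C^d$, in either the mixed or the pure model, and suppose that $\cP$ has a $(0,\eps)$-tester with $q\ge1$ copies. Let $\gamma\ge0$ and $0<\eta\le1$, and put $w=(q+\eta^{-2})\log d$.
\begin{itemize}
\item[(i)] If the given tester is for the purified distance, then $\cP$ has a $(\gamma,\,\gamma+\eta+\eps)$-tester for the purified distance.
\item[(ii)] If the given tester is for the trace distance, then $\cP$ has a $(\gamma,\,\sqrt{2\gamma}+\eta+\eps)$-tester for the trace distance.
\end{itemize}
In both cases the new tester uses $2^{O(\sqrt{w\log w})}$ copies, with an absolute implied constant.
\end{theo}

The proof uses the following result, which is established in Section~\ref{sec:remove}.

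\begin{theo}[Theorem~\ref{thm:remove} formalized]\label{thm:remove-formal}
If $(\cY,\cN)$ has a verifier of size at most $w$, then there are an integer $m=2^{O(\sqrt{w\log w})}$ and a test that accepts $\rho^{\otimes m}$ with probability at least $2/3$ for all $\rho\in\cY$, and with probability at most $1/3$ for all $\rho\in\cN$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:main-formal}]
Put $\lambda=\gamma$ in case (i) and $\lambda=\sqrt{2\gamma}$ in case (ii). Let $\cG$ be the set of states of the model at distance less than $\eps$ from $\cP$, in the distance of the given tester.

\paragraph*{A problem about pure states.}
In the mixed model, let $\cH=\C^d\otimes\C^d$, and let $\rho_\psi$ be the reduced state of $\psi$ on the first factor. In the pure model, let $\cH=\C^d$ and $\rho_\psi=\psi$. Define two sets of pure states on $\cH$:
\[
\cY=\{\psi:\dpur(\rho_\psi,\cP)\le\lambda\},\qquad
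\cN=\{\psi:\dpur(\rho_\psi,\sigma)\ge\lambda+\eta\text{ for all }\sigma\in\cG\}.
\]
If $\rho_\psi$ must be accepted by the desired tester, then $\psi\in\cY$. In case (ii) this uses $\dpur\le\sqrt{2\dtr}$. If $\rho_\psi$ must be rejected, then $\psi\in\cN$ by the triangle inequality. In case (ii) this uses $\dtr\le\dpur$. By Lemma~\ref{lem:purify}, it therefore suffices to distinguish $\cY$ from $\cN$. By Theorem~\ref{thm:remove-formal}, it suffices to construct a verifier of size $O(w)$ for them.

\paragraph*{Identical proofs.}
Let $s=\lceil3200/\eta^2\rceil$. The following test $M$ acts on $s$ copies of the input $\psi$ and on $t=s+O(q)$ further copies of $\cH$. Assume for now that these hold $v^{\otimes t}$ for a pure state $v$.
\begin{enumerate}
\item Perform $s$ swap tests between $\psi$ and $v$, and let $Z$ be the number of failures.
\item On the remaining copies of $v$, run the given tester on $\rho_v$, with its error reduced to $1/400$ by majority vote.
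\item Accept if $\sqrt{2Z/s}<\lambda+\eta/2$ and the tester accepts.
\end{enumerate}
Each swap test fails with probability $f=\dpur(\psi,v)^2/2$. For $f>0$ we have
\[
\E\big(\sqrt{Z/s}-\sqrt f\big)^2\le\E(Z/s-f)^2/f\le1/s,
\]
and for $f=0$ the left side vanishes. By Markov's inequality, $\sqrt{2Z/s}$ differs from $\dpur(\psi,v)$ by at least $\eta/2$ with probability at most $8/(s\eta^2)\le1/400$.

If $\psi\in\cY$, Uhlmann's theorem gives $v$ with $\rho_v\in\cP$ and $\dpur(\psi,v)\le\lambda$. Then $M$ accepts with probability at least $1-2/400$. If $\psi\in\cN$, then for every $v$, either $\rho_v\notin\cG$ or $\dpur(\psi,v)\ge\dpur(\rho_\psi,\rho_v)\ge\lambda+\eta$. In both cases $M$ accepts with probability at most $1/400$.

\paragraph*{Arbitrary unentangled proofs.}
Let $\Psym$ be the projector onto the symmetric subspace of $\cH^{\otimes t}$. Our verifier is $(I\otimes\Psym)M(I\otimes\Psym)$, with $B_1=\cdots=B_t=\cH$. It behaves like $M$ on $v^{\otimes t}$, so it is complete.

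For soundness, fix $\psi\in\cN$ and a product unit vector $\ket a\in\cH^{\otimes t}$. Put $\ket u=\Psym\ket a$ and $x=\|u\|^2=\langle a|u\rangle$. By Lemma~\ref{lem:banach}, there is a unit vector $\ket v$ such that
\[
\ket u=\zeta\ket v^{\otimes t}+\ket{u^\perp},\qquad x\le|\zeta|\le1,
\]
where $\ket{u^\perp}$ is orthogonal to $\ket v^{\otimes t}$. Then $\|u^\perp\|^2\le x-x^2\le1/4$. The acceptance probability is therefore
\[
\big\|\sqrt{M_\psi}\ket u\big\|^2\le\Big(\frac1{20}+\frac12\Big)^2<\frac13.
\]
The size of the verifier is $(s+t)\log\dim\cH=O(w)$, as required.
\end{proof}

\begin{rem}[Distance estimation]
Run the tester of part (i) for $\gamma=0,\eta,2\eta,\dots$, reducing the error of each run to a small multiple of $\eta$. The first accepted value estimates $\dpur(\rho,\cP)$ to within $\eps+O(\eta)$. The total number of copies is still $2^{O(\sqrt{w\log w})}$.
\end{rem}

\section{Removing unentangled proofs (Proof of Theorem~\ref{thm:remove})}\label{sec:remove}

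Fix a verifier $M$ of size at most $w$, and fix an honest proof $v_\rho$ for each $\rho\in\cY$. For a positive integer $h$, write
\[
k_h=4^h,\qquad m_h=hk_h/2.
\]
These are the numbers of proof registers and of input blocks that we use at \emph{scale} $h$. We need two statements. The first is proved in Section~\ref{sec:amp} and the second in Section~\ref{sec:scale}.

\begin{theo}[Theorem~\ref{thm:amp} formalized]\label{thm:amp-formal}
There are absolute constants $c>0$ and $h_*$ such that the following holds for every $h\ge h_*$, with $k=k_h$ and $m=m_h$. There is a test $P$ on $X^{\otimes m}\otimes B^{\otimes k}$ with two properties.
\begin{itemize}
\item[(i)] If $\rho\in\cY$, then $P$ accepts $\rho^{\otimes qm}\otimes v_\rho^{\otimes k}$ with probability at least $1-1/400$.
\item[(ii)] If $\rho\in\cN$ and $\beta_1,\dots,\beta_k$ are any states on $B$, then $P$ accepts $\rho^{\otimes qm}\otimes\beta_1\otimes\cdots\otimes\beta_k$ with probability at most $2^{-cm}=k^{-ck/4}$.
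\end{itemize}
\end{theo}

\begin{lem}\label{lem:scale}
Let $\mu$ be a finitely supported distribution on $\cY$, and let $h_0\ge4$ be an integer. There is an integer $h\in[h_0,2h_0]$ such that, with $k=k_h$ and $m=m_h$, the state
\[
\tau=\E_{\rho\sim\mu}\big[\rho^{\otimes qm}\otimes v_\rho^{\otimes k}\big]
\]
satisfies
\[
I(X^{\otimes m}:B^{\otimes k})_\tau\le\frac{16\,w\log h_0}{h_0^2}\,m.
\]
\end{lem}

\subsection{Proof of Theorem~\ref{thm:remove-formal}}

Let $h_0=\lceil C\sqrt{w\log w}\rceil$ for a large absolute constant $C$. Since $w\ge2$, we have $h_0\le2Cw$ and
\[
\frac{16\,w\log h_0}{h_0^2}\le\frac{16(\log(2C)+1)}{C^2}.
\]
Choose $C$ so that the right side is at most $c/400$, and so that $h_0\ge\max\{4,h_*\}$ and $c\,m_{h_0}\ge400$. Put $m^*=m_{2h_0}$. We first handle one distribution on yes-instances at a time.

\begin{cl}\label{cl:prior}
For every finitely supported distribution $\mu$ on $\cY$, there is a test on $X^{\otimes m^*}$ that accepts $\E_{\rho\sim\mu}\rho^{\otimes qm^*}$ with probability at least $2/3$, and accepts $\rho^{\otimes qm^*}$ with probability at most $1/3$ for every $\rho\in\cN$.
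\end{cl}

\begin{proof}
Take $h,k,m,\tau$ from Lemma~\ref{lem:scale}, and take the test $P$ of Theorem~\ref{thm:amp-formal} at scale $h$. We use only the first $m\le m^*$ input blocks. Let $\tau_X$ and $\tau_B$ be the marginals of $\tau$ on the input blocks and on the proof registers. Define a positive semidefinite operator on $X^{\otimes m}$ by
\[
Q=\Tr_{B^{\otimes k}}\big[P\,(I\otimes\tau_B)\big].
\]
Let $R$ be the spectral projector of $Q$ onto the eigenvalues smaller than $2^{-cm/2}$. Our test is $I-R$.

\emph{Soundness.} The state $\tau_B=\E_\mu v_\rho^{\otimes k}$ is a mixture of product states. So for $\rho\in\cN$, Theorem~\ref{thm:amp-formal}(ii) gives $\Tr[Q\rho^{\otimes qm}]\le2^{-cm}$. Since $I-R\preceq2^{cm/2}Q$, the acceptance probability is at most $2^{-cm/2}\le1/3$.

\emph{Completeness.} Let $y=\Tr[R\tau_X]$ be the rejection probability. We may assume $y\ge1/20$, since otherwise we are done. Regard $R$ as acting trivially on the proof registers, and consider the test $RPR$. On the product of the marginals,
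\[
\Tr[RPR\,(\tau_X\otimes\tau_B)]=\Tr[RQR\,\tau_X]\le2^{-cm/2}.
\]
Now let $\ket\Psi$ purify $\tau$. By Theorem~\ref{thm:amp-formal}(i) and~\eqref{eq:gentle}, we have $\|\sqrt P\ket\Psi-\ket\Psi\|\le1/20$. Hence
\[
\Tr[RPR\,\tau]=\big\|\sqrt PR\ket\Psi\big\|^2\ge\big|\bra\Psi\sqrt PR\ket\Psi\big|^2\ge(y-1/20)^2.
\]
Combining~\eqref{eq:info} with Lemma~\ref{lem:scale} and the choice of $C$, we obtain
\[
(y-1/20)^2\cdot\frac{cm}2\le I(X^{\otimes m}:B^{\otimes k})_\tau+1\le\frac{cm}{400}+\frac{cm}{400}.
\]
Thus $y\le1/20+1/10<1/3$.
\end{proof}

Let $\cT$ be the set of tests on $X^{\otimes m^*}$ that accept every no-instance with probability at most $1/3$. It is convex and compact. For any finite $\cY_0\subseteq\cY$, Claim~\ref{cl:prior} and the minimax theorem give a test in $\cT$ that accepts every member of $\cY_0$ with probability at least $2/3$. By compactness, one test in $\cT$ does so for all of $\cY$. It uses $qm^*=qh_04^{2h_0}$ copies. Since $q\le w$, this is $2^{O(\sqrt{w\log w})}$.\qed

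\subsection{Proof of Lemma~\ref{lem:scale}}\label{sec:scale}

For $n\ge0$, let $H(n)$ be the entropy of the state
\[
\omega_n=\E_{\rho\sim\mu}\big[(\rho^{\otimes q}\otimes v_\rho)^{\otimes n}\big]
\]
on $(X\otimes B)^{\otimes n}$. Any $j$ of the $n$ factors of $\omega_n$ are in the state $\omega_j$. So strong subadditivity gives $H(n+1)+H(n-1)\le2H(n)$, that is, $H$ is concave. Since $H(0)=0$, the entropy per copy $e(n)=H(n)/n$ is non-increasing. It lies in $[0,w]$.

Let $m,k,N$ be positive integers with $m+k\le N$. In $\omega_{m+k}$, keep only the input blocks of the first $m$ factors and the proof registers of the last $k$ factors. The result is $\E_\mu[\rho^{\otimes qm}\otimes v_\rho^{\otimes k}]$. Discarding systems does not increase mutual information, so
\[
I(X^{\otimes m}:B^{\otimes k})\le H(m)+H(k)-H(m+k).
\]
The increments of $H$ are non-increasing, and therefore
\[
\frac{H(m+k)-H(m)}k\ge\frac{H(2N)-H(N)}N=2e(2N)-e(N)\ge2e(2N)-e(k).
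\]
Together these give
\begin{equation}\label{eq:slope}
I(X^{\otimes m}:B^{\otimes k})\le2k\big(e(k)-e(2N)\big).
\end{equation}

Put $g=\lceil\log h_0\rceil$ and $J=\lfloor h_0/g\rfloor\ge h_0/(2g)$. Consider the scales $h_0,h_0+g,\dots,h_0+Jg$, all of which are at most $2h_0$. Along them $e(k_h)$ decreases by at most $w$ in total. Hence one of the first $J$ scales, call it $h$, satisfies
\[
e(k_h)-e(k_{h+g})\le w/J.
\]
Take $k=k_h$, $m=m_h$ and $N=k_{h+g}/2$. Then $m+k\le N$, because
\[
2(m+k)=(h+2)k\le(2h_0+2)k\le h_0^2k\le4^gk.
\]
Using~\eqref{eq:slope}, $k\le2m/h_0$ and $g\le2\log h_0$, we conclude that
\[
I(X^{\otimes m}:B^{\otimes k})\le\frac{2kw}J\le\frac{8wg}{h_0^2}\,m\le\frac{16\,w\log h_0}{h_0^2}\,m.
\]
This proves the lemma.\qed

\section{Superexponential soundness (Proof of Theorem~\ref{thm:amp})}\label{sec:amp}

Every node of our tree performs the test of the next lemma. The lemma is essentially the error reduction of Harrow and Montanaro~\cite{HM}. We include a proof in Section~\ref{sec:node}, since we need a version with quantum inputs and a threshold.

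\begin{lem}\label{lem:node}
There is an absolute constant $c>0$ such that for every $n\ge1$ there is a test $T_n$ on $X^{\otimes n}\otimes B^{\otimes n}\otimes B^{\otimes n}$ with two properties.
\begin{itemize}
\item[(i)] If $\rho\in\cY$, then $T_n$ accepts $\rho^{\otimes qn}\otimes v_\rho^{\otimes n}\otimes v_\rho^{\otimes n}$ with probability at least $1-2^{-cn}$.
\item[(ii)] If $\rho\in\cN$ and $\alpha,\beta$ are any states on $B^{\otimes n}$, then $T_n$ accepts $\rho^{\otimes qn}\otimes\alpha\otimes\beta$ with probability at most $2^{-cn}$.
\end{itemize}
\end{lem}

In part (ii), each of $\alpha$ and $\beta$ may be arbitrarily entangled internally. This is what allows us to reuse the proofs.

\subsection{Proof of Theorem~\ref{thm:amp-formal}}

Divide the $k=4^h$ proof registers into $2^h$ groups of size $2^h$, and place the groups at the leaves of a complete binary tree of height $h$. For $1\le\ell\le h$ there are $2^{h-\ell}$ nodes at height $\ell$. Such a node $u$ has $n_u=2^{h+\ell-1}$ registers below each of its two children. Give $u$ its own $n_u$ input blocks, which no other node uses. The numbers $n_u$ add up to $k/2$ at each height, so
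\[
\sum_u n_u=hk/2=m.
\]
Let $T_u$ be the test $T_{n_u}$, applied to the input blocks of $u$, the registers below its left child, and the registers below its right child. Let $K$ be the product of the operators $\sqrt{T_u}$ over all internal nodes, ordered so that children act before their parents. We take $P=K^\dagger K$.

\paragraph*{Completeness.}
Let $\rho\in\cY$, and let $\ket\Psi$ purify $\rho^{\otimes qm}\otimes v_\rho^{\otimes k}$. Every node has $n_u\ge2^h$. So Lemma~\ref{lem:node}(i) and~\eqref{eq:gentle} give $\|\sqrt{T_u}\ket\Psi-\ket\Psi\|\le2^{-c2^{h-1}}$. There are fewer than $2^h$ internal nodes and each $\sqrt{T_u}$ is a contraction, so by telescoping
\[
\|K\ket\Psi-\ket\Psi\|\le2^{h-c2^{h-1}}.
\]
For $h$ at least an absolute constant, this implies $\|K\ket\Psi\|^2\ge1-1/400$.

\paragraph*{Soundness.}
Let $\rho\in\cN$, and start from $\rho^{\otimes qm}\otimes\beta_1\otimes\cdots\otimes\beta_k$. For a node $u$, apply the operators belonging to the subtree of $u$, and let $\sigma_u$ be the resulting unnormalized state of the proof registers below $u$. At a leaf, $\Tr\sigma_u=1$.

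Let $u$ have children $u'$ and $u''$. Their subtrees act on disjoint systems, and the initial state is a product. So just before $\sqrt{T_u}$ acts, its systems are in the state $\rho^{\otimes qn_u}\otimes\sigma_{u'}\otimes\sigma_{u''}$. By Lemma~\ref{lem:node}(ii),
\[
\Tr\sigma_u\le2^{-cn_u}\,\Tr\sigma_{u'}\,\Tr\sigma_{u''}.
\]
By induction, the trace at the root is at most $2^{-c\sum_un_u}=2^{-cm}$. This trace is the acceptance probability of $P$.\qed

\subsection{Proof of Lemma~\ref{lem:node}}\label{sec:node}

\paragraph*{One round.}
Let $p=\kappa/6$, where $\kappa$ is the constant of Lemma~\ref{lem:prod}. On $X\otimes B\otimes B$, define the test
\[
S=p\,(M\otimes I)+(1-p)(I\otimes\Pprod).
\]
On input $\rho$ it induces the test $S_\rho=p\,M_\rho\otimes I+(1-p)\Pprod$ on $B\otimes B$. If $\rho\in\cY$, then $S_\rho$ accepts $v_\rho\otimes v_\rho$ with probability at least $a:=1-p/3$.

Let $\rho\in\cN$, and let $\alpha,\beta$ be pure states on $B$. Let $1-\delta$ be the largest squared overlap of $\alpha$ with a proof. Then $\alpha$ is within trace distance $\sqrt\delta$ of a proof, so $\Tr[M_\rho\alpha]\le1/3+\sqrt\delta$. Write $\alpha_A$ for the reduced state of $\alpha$ on the factors $B_i$ with $i\in A$. Expanding $\Pprod$ and using Lemma~\ref{lem:prod}, we get
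\[
\Tr[\Pprod(\alpha\otimes\beta)]=2^{-r}\sum_{A\subseteq[r]}\Tr[\alpha_A\beta_A]
\le2^{-r}\sum_{A\subseteq[r]}\frac{\Tr\alpha_A^2+1}2\le1-\frac{\kappa\delta}2.
\]
Since $(1-p)\kappa/2\ge5p/2$ and $\sqrt\delta-5\delta/2\le1/10$, it follows that
\begin{equation}\label{eq:round}
\Tr[S_\rho(\alpha\otimes\beta)]\le1-\frac{2p}3+p\Big(\sqrt\delta-\frac{5\delta}2\Big)\le1-\frac p2=:b.
\end{equation}
By convexity,~\eqref{eq:round} also holds for mixed $\alpha$ and $\beta$.

\paragraph*{Many rounds.}
Put $\theta=(a+b)/2$, $\Delta=(a-b)/2=p/12$ and $c=2\Delta^2$. The test $T_n$ measures $\{S,I-S\}$ on each of the $n$ triples formed by the $i$-th input block, the $i$-th left register and the $i$-th right register. It accepts if at least $\theta n$ outcomes are $S$. Part (i) follows from Hoeffding's inequality, because the outcomes are then independent.

For part (ii), let $z=e^{4\Delta}$. Expanding $(zS+(I-S))^{\otimes n}$ shows that
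\begin{equation}\label{eq:mgf}
T_n\preceq z^{-\theta n}\big(I+(z-1)S\big)^{\otimes n}.
\end{equation}
Put $G=I+(z-1)S_\rho$ and $\xi=1+(z-1)b$. By~\eqref{eq:round}, the expectation of $G$ in any product state is at most $\xi$. Each factor of $\Pprod$ is a positive multiple of the average of $u\otimes u$ over Haar-random pure states $u$. So we can write $G=\sum_jL_j\otimes L_j'$ as a finite sum with all $L_j,L_j'\succeq0$.

We claim that
\[
\Tr[G^{\otimes n}(\alpha\otimes\beta)]\le\xi^n\,\Tr\alpha\,\Tr\beta
\]
for all positive semidefinite $\alpha,\beta$ on $B^{\otimes n}$. This is trivial for $n=0$. For the inductive step, let $\alpha_j=\Tr_1[(L_j\otimes I)\alpha]$ and $\beta_j=\Tr_1[(L'_j\otimes I)\beta]$, where $\Tr_1$ traces out the first register. These operators are positive semidefinite, so
\[
\Tr[G^{\otimes n}(\alpha\otimes\beta)]=\sum_j\Tr[G^{\otimes(n-1)}(\alpha_j\otimes\beta_j)]\le\xi^{n-1}\sum_j\Tr\alpha_j\,\Tr\beta_j.
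\]
The last sum is the expectation of $G$ in the product of the first-register marginals of $\alpha$ and $\beta$. It is at most $\xi\Tr\alpha\Tr\beta$, which proves the claim.

Hoeffding's lemma gives $\xi\le\exp(4\Delta b+2\Delta^2)$. By~\eqref{eq:mgf} and the claim, the acceptance probability in part (ii) is at most
\[
(z^{-\theta}\xi)^n\le e^{-2\Delta^2n}\le2^{-cn}.
\]
This proves the lemma.\qed

\section{An unbounded gap in trace distance (Proof of Theorem~\ref{thm:trace})}\label{sec:lower}

\begin{theo}[The second half of Theorem~\ref{thm:trace} formalized]\label{thm:lower}
Let $d=2D$, and let $\cP_0$ be the set of states on $\C^2\otimes\C^D$ of the form $\ket0\bra0\otimes\sigma$. In trace distance, $\cP_0$ has a $(0,\eps)$-tester with $\lceil2/\eps^2\rceil$ copies for every $\eps>0$. For every $\gamma\in(0,1)$, any $(\gamma,\sqrt\gamma)$-tester for $\cP_0$ needs at least $0.3\,d/\sqrt\gamma$ copies.
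\end{theo}

\begin{proof}
The non-tolerant tester measures the first qubit of each copy and accepts if all outcomes are $0$. Suppose that the outcome $1$ has probability $f$. Projecting the first qubit of a purification onto $\ket0$ shows that the input is within distance $\sqrt f$ of $\cP_0$. So an $\eps$-far input has $f\ge\eps^2$, and it is accepted with probability at most $e^{-2}$.

\paragraph*{The hard instances.}
For a unitary $U$ on $\C^D$, define
\[
\rho_0=\frac1D\begin{pmatrix}(1-\gamma)I&0\\0&\gamma I\end{pmatrix},\qquad
\rho_U=\rho_0+\frac{\sqrt{\gamma(1-\gamma)}}D\begin{pmatrix}0&U^\dagger\\U&0\end{pmatrix}.
\]
The state $\rho_0$ has trace distance $\gamma$ from $\ket0\bra0\otimes I/D$. The state $\rho_U$ is obtained from $\chi\otimes I/D$, where $\ket\chi=\sqrt{1-\gamma}\ket0+\sqrt\gamma\ket1$, by applying $U$ controlled on the first qubit. This operation fixes every member of $\cP_0$. Undoing it and tracing out $\C^D$, we see that
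\[
\dtr(\rho_U,\cP_0)\ge\dtr(\chi,\ket0\bra0)=\sqrt\gamma.
\]
So a $(\gamma,\sqrt\gamma)$-tester with $m$ copies distinguishes $\omega=\rho_0^{\otimes m}$ from $\bar\omega=\E_U\rho_U^{\otimes m}$, where $U$ is Haar random. This requires $\|\bar\omega-\omega\|_1\ge2/3$.

\paragraph*{Indistinguishability.}
By H\"older's inequality, with $U$ and $V$ independent,
\[
\|\bar\omega-\omega\|_1^2\le\big\|\omega^{-1/4}(\bar\omega-\omega)\omega^{-1/4}\big\|_2^2
=\E_{U,V}\Big(\Tr\big[\rho_0^{-1/2}\rho_U\rho_0^{-1/2}\rho_V\big]\Big)^m-1.
\]
The trace is nonnegative, and a direct calculation gives
\[
\Tr\big[\rho_0^{-1/2}\rho_U\rho_0^{-1/2}\rho_V\big]=1+\frac{2\sqrt{\gamma(1-\gamma)}}D\operatorname{Re}\Tr(U^\dagger V).
\]
The matrix $W=U^\dagger V$ is Haar random. The moment $\E|\Tr W|^{2j}$ is the dimension of the commutant of $\{W^{\otimes j}\}$. By Schur--Weyl duality that commutant is spanned by permutations, so the moment is at most $j!$. Since the distribution of $W$ is invariant under a global phase, for real $x$ we have
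\[
\E\,e^{2x\operatorname{Re}\Tr W}=\sum_{j\ge0}\frac{x^{2j}}{(j!)^2}\,\E|\Tr W|^{2j}\le e^{x^2}.
\]
Using $1+t\le e^t$ and taking $x=m\sqrt{\gamma(1-\gamma)}/D$, we conclude that
\[
\frac49\le\|\bar\omega-\omega\|_1^2\le\exp\Big(\frac{m^2\gamma}{D^2}\Big)-1.
\]
Hence $m\ge\sqrt{\ln(13/9)}\,D/\sqrt\gamma\ge0.3\,d/\sqrt\gamma$.
\end{proof}

\end{document}
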